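\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.54cm]{geometry}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dv}{div}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\hT}{\widehat{\mathcal{T}}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Equivariant uniform $K$-stability for arbitrary groups and polarizations}
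\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\Delta;L)$ be a polarized log canonical pair and let $G$ be any closed subgroup of its automorphism group. We prove algebraically that uniform $K$-polystability can be checked on $G$-equivariant test configurations. Moreover, $G$-equivariant uniform $K$-stability holds exactly when the pair is uniformly $K$-polystable and $G$ is reductive with finite centralizer. For klt pairs the uniform bound already follows from $G$-equivariant $\widehat K$-polystability. For log Fano pairs we determine all groups with $\delta_G>1$.
\end{abstract}

\maketitle

\section{Introduction}

Symmetry is one of the main tools for verifying $K$-stability. Datar and Sz\'ekelyhidi \cite{DS16} showed that a Fano manifold is K\"ahler--Einstein as soon as it is $K$-polystable along the degenerations which respect a reductive group. Golota gave a numerical form to equivariant stability. He defined $\delta_G(X)$ as the infimum of $A(v)/S(v)$ over $G$-invariant divisorial valuations, where $A$ is the log discrepancy and $S$ is the expected vanishing order of $-K_X$.

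\begin{thm}[{\cite[Theorem 1.3]{Gol20}}]\label{thm:Golota}
Let $X$ be a klt Fano variety and $G\subset\Aut(X)$ a closed connected subgroup. Then $G$-equivariant uniform $K$-stability of $(X,-K_X)$ is equivalent to $\delta_G(X)>1$, and $G$-equivariant $K$-semistability is equivalent to $\delta_G(X)\geqslant1$.
\end{thm}

Versions for disconnected groups are due to Zhu and Liu--Zhu \cite{Zhu19,LZ22}. For log Fano pairs, Zhuang \cite{Zhua21} proved that $G$-equivariant $K$-semistability implies $K$-semistability, and the same for $K$-polystability when $G$ is reductive. Liu, Xu and Zhuang \cite{LXZ22} proved that $K$-polystability of a log Fano pair is automatically uniform.

For other polarizations the comparison with non-equivariant stability has been made by analysis, for smooth $X$ and reductive $G$. Tian and Zhang \cite[Theorem 5.1]{TZ26} treat semistability. Uniform polystability is reached through the existence of a constant scalar curvature K\"ahler metric, by the work of Boucksom--Jonsson \cite{BJ25b} and Trusiani \cite{Tru26}. The introductions of both papers ask for algebraic proofs and raise the singular case. For analytic progress on klt varieties see \cite{FHX26}.

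Our main result removes the assumptions on the polarization, on smoothness and on the group. Below, $M$ is the non-Archimedean Mabuchi functional, $d$ is the $L^1$-distance between test configurations, and $\cP$ is the set of real product test configurations. Uniform $K$-polystability means that $M\geqslant\varepsilon\,d(\cdot,\cP)$ for some $\varepsilon>0$.

\begin{thm}[see Theorem \ref{thm:Main} below]\label{thm:A}
Let $(X,\Delta)$ be a projective log canonical pair, $L$ an ample line bundle and $G\subset\Aut(X,\Delta;L)$ any closed subgroup.
\begin{enumerate}
\item If $M\geqslant\varepsilon\,d(\cdot,\cP)$ on $G$-equivariant test configurations for some $\varepsilon>0$, then $(X,\Delta;L)$ is uniformly $K$-polystable and $\Aut(X,\Delta;L)$ is reductive.
\item The pair is $G$-equivariantly uniformly $K$-stable if and only if it is uniformly $K$-polystable and $G$ is reductive with finite centralizer in $\Aut(X,\Delta;L)$.
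\end{enumerate}
\end{thm}

Log canonicity is the natural range, being necessary for $K$-semistability \cite[\S9]{BHJ17}. For klt pairs the constant $\varepsilon$ need not be assumed to exist. It suffices that $M$ be nonnegative on the completed space of equivariant test configurations and vanish only on $\cP$. This condition is called $G$-equivariant $\widehat K$-polystability.

\begin{thm}[see Theorem \ref{thm:Klt} below]\label{thm:B}
A polarized klt pair which is $G$-equivariantly $\widehat K$-polystable for some closed subgroup $G$ is uniformly $K$-polystable.
\end{thm}

An algebraic proof of this implication is asked for in \cite{BJ25b} even for smooth $X$ and trivial $G$. For general $L$ we make no claim about $K$-polystability in its original sense, where strict positivity is required on test configurations alone. In the Fano case we treat that notion too, and obtain the following form of Theorem \ref{thm:Golota}. For reductive $G$ it is essentially contained in \cite{Zhua21,LXZ22}.

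\begin{thm}[see Theorem \ref{thm:Fano} below]\label{thm:C}
Let $(X,\Delta)$ be a klt log Fano pair and $G\subset\Aut(X,\Delta)$ any closed subgroup. Then $G$-equivariant $K$-polystability implies $K$-polystability. Moreover, $\delta_G>1$ if and only if $(X,\Delta)$ is $K$-polystable and $G$ is reductive with finite centralizer. In all other cases $\delta_G=\delta\leqslant1$.
\end{thm}

To prove Theorem \ref{thm:A} we average a test configuration over $G$. The difficulty is that the average may be close to a product, for instance through cancellation. We show that when $M$ is small this forces the original test configuration to be close to a product.

Section 2 fixes the notation. In Section 3 we extend filtrations to the spaces $H^0(k(K_X+\Delta)+mL)$ and define averaging there. Section 4 proves Theorem \ref{thm:A} by reducing it to geometric invariant theory in three fixed degrees. Sections 5 and 6 contain the proofs of Theorems \ref{thm:B} and \ref{thm:C}.

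\section{General definitions}

\subsection{Notation and conventions}
The ground field is $\mathbb C$. Throughout, $(X,\Delta)$ is a projective log canonical pair of dimension $n\geqslant1$ with rational boundary, and $K=K_X+\Delta$. Fix $r\geqslant2$ such that $r\Delta$ is integral and $rK$ is Cartier. Replacing $L$ by a multiple, we assume that $L\pm2K$ are ample and that $R=\bigoplus R_m=\bigoplus H^0(X,mL)$ is generated in degree one. We put $H=\Aut(X,\Delta;L)$. Its central extension by $\mathbb G_m$ acting on $L$ is denoted by $\hat H$, and $G\subset H$ is a closed subgroup.

Let $I_Z$ be the ideal of the reduced union $Z$ of $\mathrm{Supp}\,\Delta$ and the non-klt locus. A \emph{level} is a pair of integers $N=(k,m)$ with $k\in r\mathbb Z_{\geqslant0}$ and $m\geqslant\max\{k,1\}$. We also write $N$ for the ample divisor $kK+mL$, and put
$$R_{0,m}=R_m,\qquad R_{k,m}=H^0(X,I_Z(kK+mL))\quad(k>0).$$

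The letter $v$ denotes a valuation $c\cdot\ord_F$, where $F$ is a prime divisor over $X$ and $c\in\mathbb Q_{\geqslant0}$. Thus the trivial valuation is allowed. Let $A(v)\geqslant0$ be the log discrepancy for $(X,\Delta)$, and let $T(v)=\sup\{v(s)/m\mid 0\ne s\in R_m\}$. There is a constant $C$ with
\begin{equation}\label{eq:Izumi}
T(v)\leqslant C\,(A(v)+v(I_Z)),\qquad\text{and }T(v)\leqslant C A(v)\text{ if the pair is klt.}
\end{equation}
Indeed, on a log resolution $X'$ the right-hand sides are multiples of log discrepancies of snc divisors with coefficients less than one. So they dominate a positive multiple of $A_{X'}$, and Izumi's inequality applies \cite{BlJ20}. The value of $C$ may change from line to line.

\subsection{Filtrations of vector spaces}
A filtration of a finite-dimensional space $U$ is a function $\chi\colon U\to\mathbb R\cup\{\infty\}$ such that $\chi(\sum c_is_i)=\min_{c_i\neq0}\chi(s_i)$ for some basis $(s_i)$ with all $\chi(s_i)$ finite. These numbers are the weights of $\chi$. Their mean, maximum and minimum are $\av\chi$, $\max\chi$ and $\min\chi$.

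Any two filtrations $\chi,\chi'$ have a common basis. Adding the weights gives a filtration $\chi\boxplus\chi'$, with
$$\{\chi\boxplus\chi'\geqslant c\}=\sum_{a+b=c}\{\chi\geqslant a\}\cap\{\chi'\geqslant b\}.$$
Let $d_p(\chi,\chi')$ be the normalized $\ell^p$-norm of the differences of the weights. The space $\Fil(U)$ of filtrations with the metric $d_2$ is the vector building of $\GL(U)$. It is a complete CAT(0) space with geodesics $(1-s)\chi\boxplus s\chi'$.

If $U$ is a representation of $\hat H$ on which $\mathbb G_m$ acts by scalars, then $G$ acts on $\Fil(U)$. The \emph{average} $\bar\chi$ is the $G$-fixed point nearest to $\chi$. The map $\chi\mapsto\bar\chi$ is $1$-Lipschitz for $d_2$. The next argument is familiar from the theory of Harder--Narasimhan filtrations \cite{Cor18}.

\begin{lem}\label{lem:Average}
If a closed convex $G$-invariant subset $Q\subset\prod_{i=1}^j\Fil(U_i)$ contains $\chi=(\chi_i)$, then it contains $\bar\chi=(\bar\chi_i)$. In particular $\av\bar\chi_i=\av\chi_i$.
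\end{lem}

\begin{proof}
The projection of $\bar\chi$ to $Q$ is $G$-fixed and is no farther from $\chi$ than $\bar\chi$ is. Hence it equals $\bar\chi$.
\end{proof}

\subsection{Test configurations}
We recall standard material from \cite{BC11,BHJ17,BJ22,BJ25a}. A filtration $\chi=(\chi_m)$ of $R$ is always multiplicative, that is, $\chi(ss')\geqslant\chi(s)+\chi(s')$, and the weights of $\chi_m$ lie in $[-Cm,Cm]$. The limits
$$E(\chi)=\lim\frac{\av\chi_m}{m},\qquad \lambda(\chi)=\lim\frac{\max\chi_m}{m}=\sup\frac{\max\chi_m}{m},\qquad d(\chi,\chi')=\lim\frac{d_1(\chi_m,\chi'_m)}{m}$$
exist. Put $J=\lambda-E$. The norm $\|\chi\|=d(\chi,0)$ is comparable to $J(\chi)+|E(\chi)|$. Adding a constant $c$ to $\chi$ means adding $cm$ to $\chi_m$.

The \emph{potential} of $\chi\in\Fil(R_l)$ is the bounded function
$$f_\chi(v)=l^{-1}\max_{0\neq s\in R_l}(\chi(s)-v(s)).$$
Normal ample test configurations correspond bijectively to potentials of filtrations with rational weights, and we identify the two. A test configuration $f$ defines the filtration $s\mapsto\inf_v(v(s)+mf(v))$ of $R$. For every filtration $\chi$ of $R$, the test configurations $f_{\lfloor\chi_l\rfloor}$ converge to $\chi$ with respect to $d$. The $G$-equivariant test configurations are the $G$-invariant potentials. As in \cite{Gol20}, the action on the central fibre need not be faithful.

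Let $\tau$ be the coordinate on $\mathbb A^1\subset\mathbb P^1$. If $\chi\in\Fil(R_l)$ has basis $(s_i)$ and nonpositive integer weights, its flag ideal on $X\times\mathbb A^1$ is $\mathfrak a_\chi=(\tau^{-\chi(s_i)}s_i)$. The valuation $\tilde v(\sum u_i\tau^i)=\min(v(u_i)+i)$ has log discrepancy $A(v)+1$, and $\tilde v(\mathfrak a_\chi)=-lf_\chi(v)$.

Take a $\mathbb G_m$-equivariant log resolution $\YY$ of $(X\times\mathbb P^1,\Delta\times\mathbb P^1+X\times0)$ and of the flag ideals in use, which is a product over $\mathbb P^1\setminus0$. Write $\YY_0=\sum b_FF$ and $v_F=b_F^{-1}\ord_F|_{\mathbb C(X)}$. For a function $g$ on valuations put $D_g=\sum b_Fg(v_F)F$. We omit pullbacks. The divisor $\LL=L+D_f$ is relatively semiample, and
\begin{equation}\label{eq:M}
E(f)=\frac{\LL^{n+1}}{(n+1)L^n},\qquad M(f)=\frac{(K+D_A)\cdot\LL^n}{L^n}-n\frac{K\cdot L^{n-1}}{L^n}E(f).
\end{equation}
The term $\mathrm{Ent}(f)=D_A\cdot\LL^n/L^n$ is the entropy. We have $f(v)=\tilde v(D_f)$ and $A(v)\geqslant\tilde v(D_A)$. Hence, for any section $u$ of a line bundle and any $a,m\geqslant0$,
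\begin{equation}\label{eq:Min}
\inf_v\big(v(u)+aA(v)+mf(v)\big)\quad\text{is attained at some }v_F.
\end{equation}

We need two more facts. First, $E$ is concave:
\begin{equation}\label{eq:Concave}
E(g)\leqslant E(f)+(D_g-D_f)\cdot\LL^n/L^n.
\end{equation}
Second, if $f\leqslant0$, then all terms of $\LL^{n+1}=\sum_{i=0}^nD_f\cdot\LL^i\cdot L^{n-i}$ are nonpositive. A fixed ample divisor $N$ is dominated by a multiple of $L$. Writing $D_f^i=D_f(\LL-L)^{i-1}$, we therefore get
\begin{equation}\label{eq:Mixed}
D_f\cdot\LL^n\geqslant\LL^{n+1},\qquad |D_f^i\cdot L^a\cdot N^{n+1-i-a}|\leqslant C_N|E(f)|\quad(i\geqslant1).
\end{equation}

\section{Adjoint filtrations}

For a potential $f$ we define a filtration of $H^0(X,kK+mL)$, and of its subspace $R_{k,m}$, by
$$f^{\ad}(u)=\inf_v\big(v(u)+kA(v)+mf(v)\big).$$
For $\chi\in\Fil(R_l)$ put $\chi^{\ad}=f_\chi^{\ad}$. At each level the map $\chi\mapsto\chi^{\ad}$ is Lipschitz, positively homogeneous and $H$-equivariant.

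\subsection{Convexity}
Let $Y=X\times\mathbb A^2_{x,y}$, let $\ell\subset\mathbb A^2$ be a line through the origin with coordinate $\tau$, and let $S=X\times\ell$. Denote by $A_Y$ and $A_S$ the log discrepancies of $(Y,\Delta\times\mathbb A^2+S)$ and $(S,\Delta\times\ell)$. The iteration in the next proof is the one used for pluricanonical extension by Berndtsson and P\u aun \cite{BP10}.

\begin{lem}\label{lem:Ext}
Let $\mathfrak a\subset\mathcal O_Y$ be generated by elements of $R_l[x,y]$. Assume that $\mathfrak a$ contains a monomial in $x,y$ which is nonzero on $\ell$, and that $\mathfrak a|_S=\mathfrak a_\chi$. Let $0\neq u\in R_{k,m}$ with $k>0$, and let $c=\lfloor\chi^{\ad}(u)\rfloor$. Then for some $0\leqslant p<k$ the section $\tau^{p-c}u$ extends to a section $U\in R_{k,m}[x,y]$ with
\begin{equation}\label{eq:Good}
w(U)+kA_Y(w)\geqslant\tfrac ml\,w(\mathfrak a)\quad\text{for all divisorial valuations $w$ over }Y.
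\end{equation}
\end{lem}

\begin{proof}
Put $u'=\tau^{-c}u$. For all divisorial $w$ over $S$ we have
\begin{equation}\label{eq:Strict}
w(u')+kA_S(w)>\tfrac ml\,w(\mathfrak a_\chi).
\end{equation}
It is enough to check this on a $\mathbb G_m$-equivariant log resolution. For $w=\tilde v$ the difference is at least $k$. For a horizontal divisor it equals $v(u)+kA(v)$, which is positive because $u$ vanishes on the non-klt locus.

Multiplying any extension of $u'$ by a high power of the given monomial, we obtain an extension $U\in R_{k,m}[x,y]$ of some $\tau^pu'$ satisfying \eqref{eq:Good}. We show that $p$ can be lowered if $p\geqslant k$.

Let $\mu\colon Y'\to Y$ be a log resolution of all the data. Write $K_{Y'}+S'+\Delta'=\mu^*(K_Y+S+\Delta\times\mathbb A^2)$, where $S'$ is the strict transform of $S$, and put
$$\Theta=\Delta'+\tfrac{k-1}{k}\dv(\mu^*U)+\tfrac m{kl}\dv(\mathfrak a).$$
For $N=kK+mL$ we have
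$$\mu^*N-\lfloor\Theta\rfloor-S'\sim_{\mathbb Q}K_{Y'}+\{\Theta\}+\tfrac m{kl}(l\mu^*L-\dv\mathfrak a).$$
The last term is nef and big over $\mathbb A^2$. By Kawamata--Viehweg vanishing, sections of $\mu^*N-\lfloor\Theta\rfloor$ extend from $S'$ to $Y'$. Since $p-1\geqslant\frac{k-1}kp$, inequality \eqref{eq:Strict} shows that $\tau^{p-1}u'$ is such a section. Its extension $U'$ is a section of $N$ on $Y$, because the negative part of $\Theta$ is exceptional.

Each component of $Z\times\mathbb A^2$ is the image of a divisor with coefficient at least one in $\Theta$. For a component of $\Delta$ this follows from $\frac1k+\frac{k-1}k=1$. So $U'\in R_{k,m}[x,y]$. Finally, $(Y',S'+\{\Theta\})$ is log canonical, whence
$$w(U')\geqslant w(\lfloor\Theta\rfloor)\geqslant w(\Theta)-w(\Delta')-A_Y(w)\geqslant\tfrac ml\,w(\mathfrak a)-kA_Y(w).\qedhere$$
\end{proof}

The following is an algebraic counterpart of Berndtsson's convexity theorem \cite{Ber09}.

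\begin{prop}\label{prop:Convex}
For $\chi_1,\chi_2\in\Fil(R_l)$ and $k>0$ we have $(\chi_1\boxplus\chi_2)^{\ad}\leqslant\chi_1^{\ad}\boxplus\chi_2^{\ad}$ in $\Fil(R_{k,m})$.
\end{prop}

\begin{proof}
By continuity, scaling and translation, we may assume that a common basis $(s_i)$ has nonpositive integer weights. Apply Lemma \ref{lem:Ext} with $\mathfrak a=(x^{-\chi_1(s_i)}y^{-\chi_2(s_i)}s_i)$, the diagonal $\ell$, and $\chi=\chi_1\boxplus\chi_2$. Write $U=\sum u_{ab}x^ay^b$.

Take $w$ in \eqref{eq:Good} to be the monomial extension of $v$ with $w(x)=1$ and $w(y)=0$. This gives $\chi_1^{\ad}(u_{ab})\geqslant-a-k$. Likewise $\chi_2^{\ad}(u_{ab})\geqslant-b-k$. Since $u=\sum_{a+b=p-c}u_{ab}$, we get
$$(\chi_1^{\ad}\boxplus\chi_2^{\ad})(u)\geqslant\chi^{\ad}(u)-3k.$$
Multiplying $\chi_1$ and $\chi_2$ by large integers removes the error term.
\end{proof}

\subsection{Admissible filtrations}

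\begin{defi}
An \emph{admissible filtration} $\Phi$ is a multiplicative family of filtrations $\Phi_N\in\Fil(R_N)$, indexed by all levels, with weights in $[-Cm,Cm]$ and such that
$$\Phi_{k,m}\geqslant(\Phi_{0,l})^{\ad}\qquad\text{for all }l\text{ and all levels with }k>0.$$
For rational $t\in[0,1]$ we put
$$E_\Phi(t)=\lim_m\frac{\av\Phi_{tm,m}}m,\qquad M(\Phi)=\liminf_{t\to0^+}\frac{E_\Phi(t)-E_\Phi(0)}t.$$
The first limit is taken over divisible $m$ and exists by \cite{BC11}. The invariants $E,\lambda,J,d$ of $\Phi$ are those of its restriction to $R$.
\end{defi}

Viewing $M$ as a derivative of the energy in the direction of $K$ follows \cite{BJ23,DZ25}.

\begin{exa}\label{exa:TC}
If $f$ is a test configuration, then $\Phi=f^{\ad}$ is admissible, since the potential of $\Phi_{0,l}$ is at most $f$. Add a constant so that $f\geqslant1$; then $\LL$ is nef and big. By \eqref{eq:Min}, the sections of $m\LL+k(K+D_A)$ on $\YY$ are spanned by the $\tau^{-a}u$ with $0\leqslant a\leqslant f^{\ad}(u)$. The codimension of $R_{k,m}$ is asymptotically negligible, so
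\begin{equation}\label{eq:Vol}
\Vol(\LL+t(K+D_A))=(n+1)(L+tK)^nE_{f^{\ad}}(t).
\end{equation}
Differentiability of the volume \cite{BFJ09} shows that $E_{f^{\ad}}$ has derivative $M(f)$ at $t=0$.
\end{exa}

\begin{exa}
A real cocharacter $\xi$ of a torus in $\hat H$ grades all the spaces $R_N$. We write $\xi$ also for the resulting family of filtrations, and $\cP$ for the set of these families. For integral $\xi$ this is Example \ref{exa:TC} for the product test configuration. Indeed, that test configuration is log canonical with its central fibre added to the boundary, so the infimum is attained on the central fibre. By scaling, continuity and linearity, every $\xi\in\cP$ is admissible, $E_\xi$ is differentiable at $0$, and $M(-\xi)=-M(\xi)$.
\end{exa}

\begin{lem}\label{lem:Ops}
Let $\Phi$ be admissible and let $\xi\in\cP$.
\begin{enumerate}
\item The levelwise average $\bar\Phi$ is admissible, and $E_{\bar\Phi}=E_\Phi$. In particular $M(\bar\Phi)=M(\Phi)$.
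\item There is an admissible filtration $\Phi\ominus\xi$ whose weights at each level are the differences of the weights of $\Phi_N$ and $\xi_N$ in a common basis. In particular $\|\Phi\ominus\xi\|=d(\Phi,\xi)$ and $M(\Phi\ominus\xi)=M(\Phi)-M(\xi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Each defining inequality involves at most three levels. By Proposition \ref{prop:Convex}, it cuts out a closed convex $H$-invariant set. So (1) follows from Lemma \ref{lem:Average}. The same proposition shows that admissibility is preserved by $\boxplus$.

For (2), consider the admissible filtrations $(\Phi\boxplus s\xi)\boxplus(-(s+1)\xi)$. Let a common basis of $\Phi_N$ and $\xi_N$ have weights $a_i$ and $b_i$. For $s\gg0$ the flag of $\Phi_N\boxplus s\xi_N$ refines that of $\xi_N$. We may then replace each basis vector by its $\xi$-homogeneous component of weight $b_i$. So at level $N$ our filtration is eventually independent of $s$ and has weights $a_i-b_i$. Define $\Phi\ominus\xi$ as the levelwise limit.
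\end{proof}

The next construction uses the two-parameter families which appear in \cite{ABHLX20}.

\begin{prop}\label{prop:Weight}
Let $\partial\in\Lie\hat H$ be nilpotent. On each $R_N$ complete $\partial$ to an $\mathfrak{sl}_2$-triple $(\partial,h,\partial^-)$, and let $\omega_N$ be the filtration by the eigenvalues of $h$. Then $\omega$ is admissible and $M(\omega)=0$.
\end{prop}

\begin{proof}
A computation in $\mathrm{SL}_2$ gives $e^{\partial/z}e^{-z\partial^-}=\kappa(z)z^h$ with $\kappa(z)=\left(\begin{smallmatrix}0&1\\-1&z\end{smallmatrix}\right)$. Since $\kappa$ is invertible over $\mathbb C[z]$,
$$\omega_N(u)=\max\{\ord_z(e^{\partial/z}\tilde u)\mid\tilde u\in R_N[z],\ \tilde u(0)=u\}.$$
Hence $\omega$ is multiplicative. Its weights are $O(m)$ because the ring $\bigoplus_N H^0(X,N)$ is finitely generated. They have mean zero, so $E_\omega\equiv0$.

It remains to compare $\omega$ with $(\omega_{0,l})^{\ad}$. Take an eigenbasis $(s_i)$ of $R_l$ with eigenvalues $a_i$, put $a=\max a_i$, and let $b$ be a positive integer. Put $z=x^by$ and $\sigma_i=x^{b(a-a_i)}e^{-z\partial^-}s_i$. The ideal $(\sigma_i)$ contains a power of $x$. Apply Lemma \ref{lem:Ext} to it, with $\ell=\{y=0\}$ and $\chi=b(\omega_{0,l}-a)$.

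The number $l(w(U)+kA_Y(w))-mw(\sigma_i)$ is the logarithmic order at $w$ of the rational pluricanonical form $U^l/\sigma_i^m$. It does not change when $w$, $U$ and $\sigma_i$ are all moved by the birational map $e^{\partial/z}$. Choosing $w$ so that it moves to $\ord_x$, we obtain from \eqref{eq:Good}
$$\ord_x(e^{\partial/z}U)+k\geqslant\tfrac ml\,ba.$$
Grade by $\deg x=1$ and $\deg y=-b$. The part of $U$ of degree $p-c$ is $x^{p-c}\tilde u(z)$ with $\tilde u(0)=u$, and it satisfies the same inequality. Therefore $b\,\omega(u)\geqslant b\,(\omega_{0,l})^{\ad}(u)-2k$. Now let $b\to\infty$.
\end{proof}

\section{Equivariant $K$-stability}

\subsection{Basic definitions}
Let $\cP^G$ be the set of $G$-invariant elements of $\cP$.

\begin{defi}[cf. \cite{BHJ17,BJ25b}]
The pair $(X,\Delta;L)$ is \emph{$G$-equivariantly uniformly $K$-stable} if there is $\varepsilon>0$ with $M(f)\geqslant\varepsilon J(f)$ for all $G$-equivariant test configurations $f$. It is \emph{$G$-equivariantly uniformly $K$-polystable} if the same holds with $d(f,\cP^G)$ in place of $J(f)$. For trivial $G$ we drop the reference to the group.
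\end{defi}

The Donaldson--Futaki invariant is at least $M$, and equals $M$ after a base change. So it may replace $M$ in these definitions. Unlike \cite{BJ25b}, we do not include any reductivity condition in the definition.

\subsection{The main result}

\begin{thm}\label{thm:Main}
For a polarized log canonical pair and any closed subgroup $G\subset H$, the following are equivalent:
\begin{enumerate}
\item there is $\varepsilon>0$ such that $M(f)\geqslant\varepsilon\,d(f,\cP)$ for all $G$-equivariant test configurations;
\item the pair is $G$-equivariantly uniformly $K$-polystable;
\item the pair is uniformly $K$-polystable.
\end{enumerate}
They imply that $H$ is reductive. The pair is $G$-equivariantly uniformly $K$-stable if and only if these conditions hold and $G$ is reductive with finite centralizer in $H$.
\end{thm}

The proof consists of Propositions \ref{prop:Approx}--\ref{prop:Key}. The first of them uses the log discrepancy models of Darvas and Zhang \cite{DZ25} and Trusiani's special Fujita approximation, which we recall.

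\begin{thm}[{\cite[Theorem B and its proof]{Tru26}}, \cite{BFJ09}]\label{thm:Tru}
Let $\BB$ be a big $\mathbb Q$-divisor on a smooth projective variety $\YY$ of dimension $n+1$. Let $\YY_j\to\YY$ be a log resolution of $|j\BB|$, with moving part $jP_j$. Along a sequence of sufficiently divisible $j$, and for every divisor $D$ on $\YY$,
$$P_j^{n+1}\to\Vol(\BB),\qquad (n+1)P_j^n\cdot D\to\tfrac{d}{ds}\big|_{s=0}\Vol(\BB+sD),\qquad P_j^n\cdot K_{\YY_j/\YY}\to0.$$
\end{thm}

\begin{prop}\label{prop:Approx}
Let $\Phi$ be admissible and $G$-invariant, with $M(\Phi)<\infty$. There are $G$-equivariant test configurations $g_i$ with $d(g_i,\Phi)\to0$ and $\limsup M(g_i)\leqslant M(\Phi)$.
\end{prop}

\begin{proof}
Add a constant so that the weights of $\Phi_{k,m}$ lie in $[m,\Lambda m]$. Put
$$\nu=\Vol^{1/(n+1)},\qquad W(t)=\big((n+1)(L+tK)^nE_\Phi(t)\big)^{1/(n+1)}.$$
Let $t\to0$ along a sequence computing $M(\Phi)$. For each $t$ take $f=f_{\lfloor\Phi_{0,l}\rfloor}$ with $d(f,\Phi)\leqslant t^2$, and put $\BB=\LL+2tD_A$ on a log resolution $\YY$ for $f$.

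Admissibility and \eqref{eq:Vol} give $\nu(\LL+t(K+D_A))\leqslant W(t)$. Since $\nu$ is concave on the big cone,
$$\nu(\BB)+\nu(\LL+2tK)\leqslant2W(t).$$
The nef divisor $\LL$ lies between $L+\YY_0$ and $L+\Lambda\YY_0$, and $L\pm K$ are nef. So Siu's inequality, in the form \cite[Corollary 3.4]{BFJ09}, gives
$$\nu(\LL\pm2tK)\geqslant\nu(\LL)\pm at-Ct^2,\qquad |a|\leqslant C,$$
where $a=2K\cdot\LL^n/\nu(\LL)^n$ and $C$ is independent of $t$ and $l$. In particular $\nu(\BB)\to W(0)$. By concavity again, the derivative of $\nu$ at $\BB$ in the direction $K+D_A$ is at most
\begin{equation}\label{eq:Der}
\frac{\nu(\BB)-\nu(\LL-2tK)}{2t}\leqslant\frac{W(t)-W(0)}t+Ct.
\end{equation}

By \eqref{eq:Min}, the moving part of $|j\BB|$ is the test configuration $g$ attached to the filtration
$$s\mapsto\big\lfloor\inf_v\big(v(s)+2tjA(v)+jf(v)\big)\big\rfloor$$
of $R_j$. It is $G$-equivariant. Also $g\geqslant f$, so $d(g,f)=E(g)-E(f)$, which tends to zero with $t$.

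The divisor $D_A$ on $\YY_j$ exceeds the pullback of the divisor $D_A$ on $\YY$ by an exceptional divisor. Its coefficients are log discrepancies of a fixed snc divisor on $\YY$, so it is at most $C_{\YY}K_{\YY_j/\YY}$. By Theorem \ref{thm:Tru}, its contribution to $M(g)$ vanishes as $j\to\infty$. Choose $j$ large for each $t$. Then Theorem \ref{thm:Tru} and \eqref{eq:Der} give
$$\limsup\,(K+D_A)\cdot P_j^n\leqslant W(0)^n\lim\frac{W(t)-W(0)}t=(L^n)M(\Phi)+n(K\cdot L^{n-1})E(\Phi).$$
By \eqref{eq:M}, this is the required inequality.
\end{proof}

The second proposition compares asymptotic invariants with a single level.

\begin{prop}\label{prop:Level}
Let $\Phi$ be admissible and let $\xi\in\cP$. The following hold with constants independent of $\Phi$ and $\xi$.
\begin{enumerate}
\item For each level $N$ with $k>0$, we have $d_\infty(\Phi_N,\xi_N)\leqslant C_N\big(|M(\Phi)-M(\xi)|+d(\Phi,\xi)\big)$.
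\item There is $m_*$ such that, for $N=(r,m)$ with $m\geqslant m_*$,
$$J(\Phi\ominus\xi)+m(E(\Phi)-E(\xi))\leqslant d_\infty(\Phi_N,\xi_N).$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Psi$ be $\Phi\ominus\xi$, translated so that $\lambda(\Psi)=0$, and fix a number $J>J(\Psi)$. It suffices to prove
\begin{itemize}
\item[(a)] $\min\Psi_N\geqslant-C_NJ$;
\item[(b)] $\max\Psi_{r,m}\geqslant-C_0J$ for all large $m$, with $C_0$ independent of $m$;
\item[(c)] $\max\Psi_N\leqslant2k|M(\Psi)|+C_NJ$.
\end{itemize}
Indeed, (a) and (c) give (1). Undoing the translation in (b) and using $\lambda=E+J$ gives (2) once $m\geqslant C_0+1$.

Below, $f=f_{\lfloor\Psi_{0,l}\rfloor}$ with $l$ large and divisible. Thus $f\leqslant0$, $E(f)\geqslant-J$, and $\Psi\geqslant f^{\ad}$ at all levels with $k>0$.

(a) Fix a rational $\epsilon\in(0,1)$. The weights of $\lfloor\Psi_{0,l}\rfloor$ are nonpositive with mean at least $-lJ$. So the sections of weight at least $-2\epsilon^{-n}lJ$ form a subspace of codimension at most $\frac12\epsilon^n\dim R_l<\dim R_{\epsilon l}$. Given $v$, choose $s_0\in R_{(1-\epsilon)l}$ with $v(s_0)=0$. Our subspace meets $s_0R_{\epsilon l}$ nontrivially, whence
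\begin{equation}\label{eq:Lower}
f(v)\geqslant-\epsilon T(v)-2\epsilon^{-n}J.
\end{equation}
Combining this with \eqref{eq:Izumi}, we get for every fixed $m_0$ a constant $C$ such that
\begin{equation}\label{eq:Lower2}
v(I_Z)+A(v)+m_0f(v)\geqslant-CJ\qquad\text{for all }v.
\end{equation}
Taking $m_0=m$ proves (a).

(b) Fix $m_1$ and $0\ne u_2\in R_{r,m_1}$. Put $m_0=m_1+n+1$ and let $m>m_0$. As $\lambda(\Psi)=0$, for large $l$ there is $0\neq s\in R_l$ with $\lfloor\Psi(s)\rfloor\geqslant-lJ/m$. By Nadel vanishing and Castelnuovo--Mumford regularity \cite{Laz04}, the sheaf
$$\mathcal O((m-m_1)L)\otimes\mathcal J\big(X,\Delta+\tfrac{m-m_0}l\dv s\big)$$
has a nonzero section $u_1$. It satisfies
$$v(u_1)+A(v)\geqslant\tfrac{m-m_0}l\,v(s)\geqslant-(m-m_0)f(v)-J.$$
Adding \eqref{eq:Lower2} and using $r\geqslant2$, we find $\Psi(u_1u_2)\geqslant-C_0J$.

(c) Let $0\ne u\in R_N$ satisfy $\Psi(u)\geqslant c$ for a rational $c>0$. We build from $u$ a test configuration for the polarization $N$ and use it to bound $E_\Psi$ from below. Constants $C$ may depend on $N$.

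Filter $H^0(X,jN)$ by $\psi(s)=\inf_v(v(s)+jmf(v))$. Take a general section $s_0$ of $j(mL-kK)$, so that $v_F(s_0)=0$ for all $F$. By \eqref{eq:Min} and $f\leqslant0$, the number $\psi(s)$ is at least the weight of $ss_0\in R_{2jm}$ for $f$. These weights are nonpositive, and $s_0H^0(X,jN)$ has a fixed positive proportion of the dimension of $R_{2jm}$. Hence $E_N(\psi)\geqslant-CJ$, where $E_N$ is the energy for the polarization $N$.

Approximating $\psi$, we get a test configuration $g_0\leqslant mf$ for $N$ with $E_N(g_0)\geqslant-CJ$. Put
$$g(v)=\max\{g_0(v)-c,\,-v(u)\}.$$
This is a test configuration for $N$ with $g\leqslant0$ and $E_N(g)\geqslant-c-CJ$. It vanishes at the trivial valuation, so $D_g\cdot L^n=0$.

For small rational $\epsilon>0$ the divisor $L-\epsilon N$ is ample, so $\epsilon g$ is a test configuration for $L$. Expand $(L+\epsilon D_g)^{n+1}$ and apply \eqref{eq:Mixed} with the roles of $L$ and $N$ exchanged. This gives $E(\epsilon g)\geqslant-C\epsilon^2(c+J)$. Then \eqref{eq:Concave} and \eqref{eq:Mixed} yield
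$$\epsilon\,D_g\cdot\LL^n/L^n\geqslant E(\epsilon g)+nE(f)\geqslant-C\epsilon^2(c+J)-nJ.$$
Fix $\epsilon$ with $C\epsilon\leqslant\frac12$ and put $\mathcal N=N+D_{g+c}$. Since $|N\cdot\LL^n|\leqslant CJ$, we obtain
\begin{equation}\label{eq:Slope}
\mathcal N\cdot\LL^n/L^n\geqslant c/2-CJ.
\end{equation}

For rational $\theta>0$, the test configuration $\LL+\theta\mathcal N$ for $L+\theta N$ is generated by products of three kinds of sections: elements of $R_l$ weighted by $\lfloor\Psi\rfloor$, sections of $jN$ weighted by $\lfloor\psi\rfloor$, and $u$ with weight $c$. Fix $0\ne u_0\in R_N$. For sections $s_i$ of the second kind, admissibility gives
$$\Psi(u_0s_1\cdots s_b)\geqslant\textstyle\sum\psi(s_i)+m\inf f.$$
So multiplication by $u_0$ maps the generated filtration into $\Psi$, with a loss of weight independent of the degree. Its image has negligible codimension. Consequently
$$(1+\theta m)E_\Psi\Big(\frac{\theta k}{1+\theta m}\Big)\geqslant\frac{(\LL+\theta\mathcal N)^{n+1}}{(n+1)(L+\theta N)^n}\geqslant E(f)+\theta(c/2-CJ)-C'\theta^2,$$
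by \eqref{eq:Slope}. Here $C'$ does not depend on $l$, because $f$ and $g$ are bounded independently of $l$. Let $l\to\infty$ and then $\theta\to0$. We get $kM(\Psi)+mE(\Psi)\geqslant c/2-CJ$. As $E(\Psi)\leqslant0$, this proves (c).
\end{proof}

We now set up the invariant theory. Fix $N=(r,m)$ with $m\geqslant m_*$ so large that $R_N$ and $R_{2N}$ generate the corresponding twists of $I_Z$ and embed the blow-up $\tilde X$ of $Z$. Choose $q\geqslant2$ such that the second image is cut out in degree $q$. Put $I=\{N,2N,2qN\}$ and $\Gamma=\prod_{N'\in I}\GL(R_{N'})$. Let $\mathbf m$ be the pair of multiplication maps
$$\mathrm{Sym}^2R_N\to R_{2N},\qquad \mathrm{Sym}^qR_{2N}\to R_{2qN},$$
viewed as a vector in a representation of $\Gamma$. Let $\Gamma_{\mathbf m}$ be its stabilizer.

\begin{prop}\label{prop:GIT}
The groups $\Gamma_{\mathbf m}^0$ and $\hat H^0$ have the same image in $\GL(R_N)$. There is a constant $C$ such that every admissible $\Phi$ satisfies
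\begin{equation}\label{eq:GIT}
\inf_{\xi\in\cP}d_\infty(\Phi_N,\xi_N)\leqslant C\inf_{\eta\in\cP}\max_{N'\in I}d_\infty(\bar\Phi_{N'},\eta_{N'}).
\end{equation}
If the right-hand side vanishes and $\Phi$ has integer weights, then $(\Phi_{N'})_{N'\in I}$ is defined by a cocharacter of $\Gamma_{\mathbf m}$.
\end{prop}

\begin{proof}
The group $\Gamma_{\mathbf m}^0$ acts on $\tilde X$. It preserves the base locus of $R_N^2\subset R_{2N}$, which is the preimage of $Z$. By Blanchard's lemma the action descends to $X$. It preserves each component of $Z$, hence $\Delta$. It also preserves the class of $L$, since the group is connected and linear. An element of $\Gamma_{\mathbf m}$ acting trivially on $\tilde X$ is a scalar on $R_{2N}$, and therefore on $R_N$. Since $\hat H$ fixes $\mathbf m$ and its image contains the scalars, the first assertion follows. Note that $\hat H\to\GL(R_N)$ has finite kernel.

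Let $O$ be the orbit of $\mathbf m$. By \cite[Lemma 1.1]{Kem78} there is an equivariant morphism $\pi$ from $\overline O$ to a representation of $\Gamma$ with $\pi^{-1}(0)=\overline O\setminus O$. A point $\chi\in\prod_I\Fil(R_{N'})$ filters every representation of $\Gamma$. Put $\rho(\chi)=\chi(\pi(\mathbf m))$. On each apartment, $\rho$ is a minimum of linear forms $\beta$ taken from a fixed finite set. So $\rho$ is concave, Lipschitz and $H$-invariant, and it vanishes on $\cP$. Lemma \ref{lem:Average} gives $\rho(\Phi)\leqslant\rho(\bar\Phi)$, and $\rho(\bar\Phi)$ is bounded by the right-hand side of \eqref{eq:GIT} for a suitable $C$.

Choose an apartment containing $\Phi$. By multiplicativity, $\Phi$ lies in the rational polyhedral cone $Q=\{\chi\mid\chi(\mathbf m)\geqslant0\}$ of this apartment. The integral points of $Q$ are the cocharacters $\gamma$ for which $\lim_{\tau\to0}\gamma(\tau)\mathbf m$ exists. Hence the forms $\beta$ defining $\rho$ are nonnegative on $Q$.

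Choose $\beta$ with $\beta(\Phi)=\rho(\Phi)$. Write $\Phi$ as a nonnegative combination of generators of $Q$, and discard those on which $\beta$ is positive. This moves $\Phi$ into the face $Q\cap\{\beta=0\}$, by a distance at most $C\rho(\Phi)$. The constant is uniform, since only finitely many pairs $(Q,\beta)$ occur up to conjugacy.

If $\gamma$ is an integral point of this face, then $\pi$ does not vanish at $\lim\gamma(\tau)\mathbf m$, so the limit lies in $O$. By \cite[Theorem 3.3]{BMRT13}, such a limit is conjugate to $\mathbf m$ under the unipotent radical of the parabolic subgroup of $\gamma$. Thus a conjugate of $\gamma$ defining the same filtrations fixes $\mathbf m$. This proves the last assertion. Since rational points are dense in the face, it also proves \eqref{eq:GIT}.
\end{proof}

\begin{prop}\label{prop:Key}
Assume that $M\geqslant0$ on $G$-equivariant test configurations. Then $M=0$ on $\cP$, and there is a constant $C$ such that every admissible $\Phi$ satisfies
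\begin{equation}\label{eq:Key}
d(\Phi,\cP)\leqslant C\big(M(\Phi)+d(\bar\Phi,\cP)\big).
\end{equation}
If $H$ is not reductive, there is a $G$-invariant admissible $\Phi$ with $M(\Phi)=0$ and $d(\Phi,\cP)>0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:Ops} and Proposition \ref{prop:Approx}, we have $M(\Phi)=M(\bar\Phi)\geqslant0$ for every admissible $\Phi$. Applied to $\pm\xi$, this gives $M=0$ on $\cP$.

Fix a number $\sigma>M(\Phi)+d(\bar\Phi,\cP)$ and choose $\eta\in\cP$ with $d(\bar\Phi,\eta)\leqslant\sigma$. By Proposition \ref{prop:Level}(1), $\bar\Phi$ and $\eta$ are $C\sigma$-close at the levels in $I$. By \eqref{eq:GIT} there is $\xi\in\cP$ with $d_\infty(\Phi_N,\xi_N)\leqslant C\sigma$. Averaging is Lipschitz, so $d_\infty(\bar\xi_N,\eta_N)\leqslant C\sigma$. Proposition \ref{prop:Level}(2), applied to $\bar\xi$ and $\eta$, gives
$$E(\xi)=E(\bar\xi)\leqslant E(\eta)+C\sigma\leqslant E(\Phi)+C\sigma.$$
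Applied to $\Phi$ and $\xi$, it gives
$$J(\Phi\ominus\xi)+m(E(\Phi)-E(\xi))\leqslant C\sigma.$$
Together these bound $J(\Phi\ominus\xi)$ and $|E(\Phi\ominus\xi)|$ by $C\sigma$. Hence $d(\Phi,\xi)\leqslant C\sigma$, which proves \eqref{eq:Key}.

Let $\mathfrak u$ be the Lie algebra of the unipotent radical of $\hat H$. Suppose that $0\neq\partial\in\mathfrak u$, and take $\omega$ from Proposition \ref{prop:Weight}. We claim that $\Phi=\bar\omega$ has the required properties. If $d(\bar\omega,\cP)=0$, then Propositions \ref{prop:Level}(1) and \ref{prop:GIT} show that $\omega$ is defined, at the levels in $I$, by a cocharacter of $\Gamma_{\mathbf m}$. Let $h\in\Lie\Gamma_{\mathbf m}$ be its generator, and let $\partial_2\in\Lie\Gamma_{\mathbf m}$ be the component of $\partial$ of degree two for $h$.

The pair $(\partial_2,h)$ is isomorphic to the pair induced on the graded spaces of $\omega$. So it extends to an $\mathfrak{sl}_2$-triple $(\partial_2,h,\partial^-)$ in $\Lie\Gamma$. The vector $\mathbf m$ is killed by $\partial_2$ and $h$, hence also by $\partial^-$. Therefore the triple acts on $R_N$ through $\Lie\hat H$. There $\partial_2$ lies in the ideal $\mathfrak u$, and so does $h=[\partial_2,\partial^-]$. Being semisimple and nilpotent, $h$ vanishes on $R_N$. This forces $\partial=0$, a contradiction.
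\end{proof}

\begin{lem}\label{lem:Group}
Let $H$ be reductive. If $G$ is reductive with finite centralizer, then $\cP^G$ consists of constants. Otherwise it contains a nonconstant integral element.
\end{lem}

\begin{proof}
The stabilizer of $\xi\in\cP$ is the semidirect product of the centralizer of the cocharacter and a unipotent group. By Mostow's theorem, a reductive group fixing $\xi$ centralizes some real cocharacter defining it. This gives the first assertion.

If $G$ is reductive, so is its centralizer, which therefore contains $\mathbb G_m$ when it is infinite. If $G$ is not reductive, then by the Borel--Tits theorem it normalizes a proper parabolic subgroup of $\hat H^0$. The sum of the coroots of its unipotent radical defines a nonconstant element of $\cP$. This element depends only on the parabolic subgroup, so it is $G$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
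Both (2) and (3) imply (1). Assume (1). By Proposition \ref{prop:Approx}, every admissible $\Phi$ satisfies
$$M(\Phi)=M(\bar\Phi)\geqslant\varepsilon\,d(\bar\Phi,\cP).$$
Now Proposition \ref{prop:Key} shows that $H$ is reductive and that $d(\Phi,\cP)\leqslant CM(\Phi)$. Taking $\Phi=f^{\ad}$ gives (3).

We deduce (2). As $H$ is reductive, $\cP$ is the vector building of $\hat H^0$. It is complete, and any two of its points come from one maximal torus. So $\xi\mapsto\xi_N$ identifies $\cP$ with a closed convex subset of $\Fil(R_N)$, and on it $d$ is comparable to $d_2$.

Let $\Phi=f^{\ad}$ be $G$-invariant and let $\sigma>M(f)$. Choose $\xi\in\cP$ with $d(\Phi,\xi)\leqslant C\sigma$. By Lemma \ref{lem:Average}, the average of $\xi_N$ equals $\xi'_N$ for some $\xi'\in\cP^G$. Since $\Phi_N$ is a fixed point, Proposition \ref{prop:Level}(1) gives
$$d_2(\xi_N,\xi'_N)\leqslant d_2(\xi_N,\Phi_N)\leqslant C\sigma.$$
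Thus $d(f,\xi')\leqslant C\sigma$, which proves (2).

Finally, $J$ is comparable to the distance from the constants, and $M$ vanishes on $\cP$ under (1). So the last assertion follows from the equivalence just proved and Lemma \ref{lem:Group}.
\end{proof}

\section{Klt pairs}

In this section $(X,\Delta)$ is klt. Let $\hT$ be the $d$-completion of the space of test configurations, and let $\hT^G$ be the closure of the $G$-equivariant ones. The space $\hT$ is the space $\mathcal E^1$ of Boucksom and Jonsson, by \cite{BJ25a} and, for singular $X$, \cite{FHX26}. We do not use this identification. We do use the following facts from \cite{BJ22,BJ25a,BJ23}.

\begin{itemize}
\item[(F1)] On bounded sets of test configurations, $d$ is uniformly equivalent to the quasi-metric
$$|\sup f-\sup g|+(D_f-D_g)\cdot\big((L+D_g)^n-(L+D_f)^n\big).$$
\item[(F2)] Let $a=c(g'-g'')$, where $g',g''$ are test configurations and $c\in\mathbb Q_{>0}$. Define $M_a$ by \eqref{eq:M} with $D_a$ in place of $D_A$. Then $M_a$ is uniformly continuous on bounded sets, with a modulus depending only on bounds for $c$, $\|g'\|$ and $\|g''\|$. We have $M=\sup_{a\leqslant A}M_a$, and this formula defines the lower semicontinuous extension of $M$ to $\hT$.
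\end{itemize}

The pair is \emph{$G$-equivariantly $\widehat K$-polystable} if $M\geqslant0$ on $\hT^G$, with equality only at points of $\cP$.

\begin{thm}\label{thm:Klt}
A $G$-equivariantly $\widehat K$-polystable klt pair is uniformly $K$-polystable.
\end{thm}

The proof adapts the generic limit argument of Blum and Jonsson \cite{BlJ20}. It needs an approximation by bounded families.

\begin{lem}\label{lem:Quant}
Given $B,\epsilon>0$, there are integers $l,\Lambda$ with the following property. Let $f$ be an $H$-equivariant test configuration with $\sup f=0$ and $J(f)+\mathrm{Ent}(f)\leqslant B$. Then $d(f,f_\chi)\leqslant\epsilon$ for some $H$-invariant $\chi\in\Fil(R_l)$ with integer weights in $[-\Lambda,0]$.
\end{lem}

\begin{proof}
Fix a small $s>0$ and put $\chi(u)=\lfloor\inf_v(v(u)+lsA(v)+lf(v))\rfloor$ on $R_l$. Then $f_\chi\leqslant f+sA$. By \eqref{eq:Lower} and \eqref{eq:Izumi}, the weights of $\chi$ lie in $[-C_sl,0]$. All constants here are independent of $f$.

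Let $X'\to X$ be a log resolution. Let $\mathfrak a$ be a flag ideal defining $f$ in degree $p$, and put $\mathcal J=\mathcal J(X'\times\mathbb A^1,\mathfrak a^{(l-l_0)/p})$, with $l_0$ to be chosen. By Nadel vanishing and regularity \cite{Laz04}, there is a fixed divisor $P$ on $X'$ such that $\mathcal O((l-l_0)L+P)\otimes\mathcal J$ is generated by sections of the form $\tau^au$. Choose $l_0$ so that $l_0L-P$ has a nonzero section $u_0$.

Each generator satisfies $v(u)+a+A_{X'}(v)+1\geqslant-(l-l_0)f(v)$. We also have $A_{X'}\leqslant CA$ and $f\geqslant-T\geqslant-CA$. Hence $\chi(uu_0)\geqslant-a-1$ when $ls$ is large. Subadditivity of multiplier ideals gives $\tilde v(\mathcal J)\leqslant-lf(v)$. Therefore
$$lf_\chi(v)\geqslant lf(v)-v(u_0)-1.$$
Fix a nonzero $u_1\in R_{l_1}$ divisible by $u_0$ on $X'$. The map $u_1^j\colon R_{jl}\to R_{j(l+l_1)}$ takes weights for $f$ to weights for $f_\chi$ with a loss of at most $C_sj$. Its image has relative codimension $O(1/l)$, and $f_\chi\geqslant-C_s$. So $E(f_\chi)\geqslant E(f)-C_s/l$.

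For $g=\max\{f,f_\chi\}$, inequality \eqref{eq:Concave} gives $E(g)\leqslant E(f)+sB$. Thus
$$d(f,f_\chi)\leqslant2E(g)-E(f)-E(f_\chi)\leqslant2sB+C_s/l.$$
Choose $s$ first and then $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Klt}]
If $H$ were not reductive, Propositions \ref{prop:Key} and \ref{prop:Approx} would give a point of $\hT^G\setminus\cP$ with $M\leqslant0$. So $H$ is reductive, and $\cP^H$ is the space of real cocharacters of the centre of $\hat H$.

Suppose that the pair is not uniformly $K$-polystable. By Theorem \ref{thm:Main} for the group $H$, after rescaling, there are $H$-equivariant test configurations $f_i$ with $M(f_i)\to0$ and $1\leqslant d(f_i,\cP^H)\leqslant2$. Twisting by a rational central cocharacter preserves test configurations. It also preserves $M$, which vanishes on $\cP$ (see \cite{Li22}). So we may assume that $\sup f_i=0$ and that $\|f_i\|$ is bounded. Then $\mathrm{Ent}(f_i)$ is bounded, by \eqref{eq:M} and \eqref{eq:Mixed}. Let $g_i^\epsilon$ be the approximation of $f_i$ given by Lemma \ref{lem:Quant}.

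Let $k_0\subset\mathbb C$ be a countable algebraically closed field of definition of the pair and of $H$. Let $\Omega$ be the ultrapower of $\mathbb C$ for a nonprincipal ultrafilter on $\mathbb N$. It is algebraically closed of the cardinality of the continuum, so $\Omega\simeq\mathbb C$ over $k_0$. We may therefore seek a contradiction over $\Omega$.

For fixed $\epsilon$, the filtrations defining the $g_i^\epsilon$ are $H$-fixed points of a finite union of flag varieties. They determine an $\Omega$-point, hence an $H$-equivariant test configuration $g^\epsilon$ over $\Omega$. Any finite set of test configurations over $\Omega$, together with a common log resolution, spreads out over a finitely generated $k_0$-algebra. For almost all $i$ it thus has an $i$-th specialization with the same intersection numbers and discrepancies.

By (F1), the $g^\epsilon$ form a Cauchy family as $\epsilon\to0$. Let $g\in\hT^H$ be the limit. If $g$ lay in $\cP$, it would lie in $\cP^H$. It would then be arbitrarily close to rational central cocharacters, which are defined over $k_0$. Specializing and using (F1) would contradict $d(f_i,\cP^H)\geqslant1$. So $g\notin\cP$.

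Let $a\leqslant A$ be as in (F2), over $\Omega$. The inequality $a\leqslant A$ can be checked on a log resolution, so it holds for almost all specializations $a_i$. By (F2), for almost all $i$,
$$M_a(g^\epsilon)=M_{a_i}(g_i^\epsilon)\leqslant M_{a_i}(f_i)+o(1)\leqslant M(f_i)+o(1),$$
where $o(1)$ tends to zero with $\epsilon$, uniformly in $i$. Hence $M_a(g)\leqslant0$ for every $a$, and $M(g)\leqslant0$. Since $\hT^H\subset\hT^G$, this is a contradiction.
\end{proof}

\section{Log Fano pairs}

Let $(X,\Delta)$ be klt and $L=-pK$. For any closed subgroup $G$, put $\delta_G=\inf A(v)/S(v)$, where $S$ is computed for $-K$. The infimum is over nontrivial $G$-invariant divisorial valuations, and is $+\infty$ if there are none. For trivial $G$ we write $\delta$. For disconnected groups this differs from the invariant of \cite{LZ22}, which uses orbits of divisors.

\begin{thm}\label{thm:Fano}
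If $(X,\Delta)$ is $G$-equivariantly $K$-polystable, then it is $K$-polystable. Moreover, the following are equivalent:
\begin{enumerate}
\item $\delta_G>1$;
\item $A(v)>S(v)$ for every nontrivial $G$-invariant divisorial valuation;
\item the pair is $G$-equivariantly $K$-stable;
\item the pair is $G$-equivariantly uniformly $K$-stable;
\item the pair is $K$-polystable, and $G$ is reductive with finite centralizer in $H$.
\end{enumerate}
If they fail, then $\delta_G=\delta\leqslant1$.
\end{thm}

\begin{proof}
Suppose first that the pair is not $K$-semistable. By \cite[Theorems 1.1 and 1.2]{Zhua21}, it is not $G$-equivariantly $K$-semistable and $\delta_G=\delta<1$. So all the conditions fail.

Suppose next that it is $K$-semistable but not $K$-polystable. Let $H_0$ be the reductive automorphism group of its $K$-polystable degeneration. Near that point the $K$-moduli stack has an \'etale chart $[\mathrm{Spec}\,B/H_0]$ which preserves stabilizers and sends closed points to closed points (\cite{ABHLX20}; see \cite[\S2.4]{LZ22}). Our pair corresponds to a point $b$ with stabilizer $H$ and nonclosed orbit.

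By Kempf's theorem \cite{Kem78}, there is a cocharacter $\gamma$ which moves $b$ to a closed orbit and whose parabolic subgroup contains $H$. Pull back the universal family along $\tau\mapsto\gamma(\tau)b$. We get a special test configuration with $K$-polystable central fibre. It is not a product, and its Donaldson--Futaki invariant is zero. It is $H$-equivariant: an element $h\in H$ acts by $\gamma(\tau)h\gamma(\tau)^{-1}$, which is regular at $\tau=0$. Its valuation is $H$-invariant and satisfies $A=S$ by \cite{Fuj19}. This proves the first assertion, and shows that (1)--(5) fail with $\delta_G=\delta=1$.

Finally, let the pair be $K$-polystable. By \cite{LXZ22} it is reduced uniformly $K$-stable, which gives Theorem \ref{thm:Main}(1) for a maximal torus. So it is uniformly $K$-polystable. If (5) fails, Lemma \ref{lem:Group} provides a nontrivial $G$-equivariant product test configuration, and we conclude as in the previous case.

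If (5) holds, then (4), and hence (3), follows from Theorem \ref{thm:Main}. For a $G$-invariant $v$ put $\Phi(u)=v(u)+kA(v)$. This filtration is admissible, because the potential of $\Phi_{0,l}$ vanishes at $v$. We have $E_\Phi(t)=tA(v)+(p-t)S(v)$, so $M(\Phi)=A(v)-S(v)$. Also $J(\Phi)\geqslant pS(v)/n$ by \cite{BlJ20}. Proposition \ref{prop:Approx} and (4) now give $A(v)-S(v)\geqslant\varepsilon S(v)$ with $\varepsilon>0$ independent of $v$. This proves (1) and (2).
\end{proof}

\begin{rmk}
The first assertion differs from the statement in the introduction of \cite{Zhua21} that reductivity of $G$ cannot be dropped. It matters here that $G$ need not act faithfully on the central fibre. In the degeneration above, the elements of $H$ lying in the unipotent radical of Kempf's parabolic subgroup act trivially there. Canonical degenerations of this kind are studied in \cite{IN23}.
\end{rmk}

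\begin{thebibliography}{ABHLX20}

\bibitem[ABHLX20]{ABHLX20} J. Alper, H. Blum, D. Halpern-Leistner, C. Xu, \emph{Reductivity of the automorphism group of K-polystable Fano varieties}, Invent. Math. 222 (2020).

\bibitem[BMRT13]{BMRT13} M. Bate, B. Martin, G. R\"ohrle, R. Tange, \emph{Closed orbits and uniform $S$-instability in geometric invariant theory}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem[Ber09]{Ber09} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. 169 (2009).

\bibitem[BP10]{BP10} B. Berndtsson, M. P\u aun, \emph{Bergman kernels and subadjunction}, arXiv:1002.4145.

\bibitem[BlJ20]{BlJ20} H. Blum, M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

\bibitem[BC11]{BC11} S. Boucksom, H. Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. 147 (2011).

\bibitem[BFJ09]{BFJ09} S. Boucksom, C. Favre, M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009).

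\bibitem[BHJ17]{BHJ17} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).

\bibitem[BJ22]{BJ22} S. Boucksom, M. Jonsson, \emph{Global pluripotential theory over a trivially valued field}, Ann. Fac. Sci. Toulouse Math. 31 (2022).

\bibitem[BJ23]{BJ23} S. Boucksom, M. Jonsson, \emph{A non-Archimedean approach to K-stability, II}, J. Reine Angew. Math. 805 (2023).

\bibitem[BJ25a]{BJ25a} S. Boucksom, M. Jonsson, \emph{A non-Archimedean approach to K-stability, I}, Ann. Inst. Fourier 75 (2025).

\bibitem[BJ25b]{BJ25b} S. Boucksom, M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.

\bibitem[Cor18]{Cor18} C. Cornut, \emph{On Harder--Narasimhan filtrations and their compatibility with tensor products}, Confluentes Math. 10 (2018).

\bibitem[DZ25]{DZ25} T. Darvas, K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, preprint, 2025.

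\bibitem[DS16]{DS16} V. Datar, G. Sz\'ekelyhidi, \emph{K\"ahler--Einstein metrics along the smooth continuity method}, Geom. Funct. Anal. 26 (2016).

\bibitem[FHX26]{FHX26} Y. Fang, J. Han, M. Xia, \emph{The envelope property for unibranch projective varieties}, arXiv:2611.26301.

\bibitem[Fuj19]{Fuj19} K. Fujita, \emph{A valuative criterion for uniform K-stability of $\mathbb Q$-Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem[Gol20]{Gol20} A. Golota, \emph{Delta-invariants for Fano varieties with large automorphism groups}, arXiv:1907.06261.

\bibitem[IN23]{IN23} A. Ib\'a\~nez N\'u\~nez, \emph{Refined Harder--Narasimhan filtrations in moduli theory}, preprint, 2023.

\bibitem[Kem78]{Kem78} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Li22]{Li22} C. Li, \emph{$G$-uniform stability and K\"ahler--Einstein metrics on Fano varieties}, Invent. Math. 227 (2022).

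\bibitem[LXZ22]{LXZ22} Y. Liu, C. Xu, Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).

\bibitem[LZ22]{LZ22} Y. Liu, Z. Zhu, \emph{Equivariant K-stability under finite group action}, arXiv:2001.10557.

\bibitem[TZ26]{TZ26} G. Tian, K. Zhang, \emph{On the geometry of K-semistable manifolds}, arXiv:2612.01921.

\bibitem[Tru26]{Tru26} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, with an appendix by S. Boucksom, arXiv:2605.30063.

\bibitem[Zhu19]{Zhu19} Z. Zhu, \emph{A note on equivariant K-stability}, arXiv:1907.07655.

\bibitem[Zhua21]{Zhua21} Z. Zhuang, \emph{Optimal destabilizing centers and equivariant K-stability}, Invent. Math. 226 (2021).

\end{thebibliography}

\end{document}
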